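\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Sd}{\mathfrak{S}_d}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CH}{\mathrm{CH}}
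\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\FT}{\mathrm{FT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Finite-dimensionality of iterated motivic Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Schur-finiteness conjecture for the motives obtained from rank one sheaves on the affine line, with arbitrary wild or irregular ramification, by iterating Fourier transforms, twists and homographies. We prove the stronger conjecture of Kimura and O'Sullivan for chains of polynomial potentials of any length and, under a mild condition at infinity, for the Artin--Schreier surfaces $z^q-z=f(x)+xy+g(y)$, where $f$ and $g$ are rational functions with poles of order prime to $q$. The motives of these surfaces need not be of abelian type. Over finite fields we deduce Parshin's conjecture for them.
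\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$. A motive over $k$ is \emph{finite-dimensional} if it is the sum of a motive killed by an exterior power and a motive killed by a symmetric power. Kimura \cite{Kim} and O'Sullivan conjectured that all Chow motives are finite-dimensional. For mixed motives one expects the weaker property of being killed by some Schur functor, called \emph{Schur-finiteness}, cf.\ \cite{Maz,Ayo}. Both conjectures are open for surfaces. The cases that we know in the literature are obtained by reduction to curves, so that the pure motives involved are of abelian type; see \cite{Via}, and \cite{FF} for recent progress on K3 surfaces.

Wild ramification provides a large supply of other motives. By a theorem of Arinkin \cite{Ari}, which extends Katz's algorithm \cite{Kat96} to irregular singularities, every irreducible rigid connection on the line is built from the trivial one using Fourier transforms, homographies and twists by connections of rank one. These operations make sense for motivic sheaves, where we always extend by zero across singular points. If $p>0$, the Fourier kernel $\E(xy)$ is the Artin--Schreier motive and we stay within Voevodsky's motives. If $p=0$, we use exponential motives. The allowed twists (Definition \ref{def:rankone}) include all characters of abelian covers and $\E(g)$ for every rational function $g$. Write $\cK_\chi$ for the Kummer motive of a non-trivial character $\chi$.

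\begin{theorem}[cf.\ Section \ref{sec:schur}]\label{thm:A}
Let $\cE$ be a motivic sheaf on $\A^1$ obtained from the constant sheaf by finitely many Fourier transforms, homographies and rank one twists.
\begin{enumerate}
\item There is an $s_0$ such that, for $s\geq s_0$ and distinct $b_1,\dots,b_s\in k$, the motive
\[
R\Gamma_c\big(\A^1,\cE\otimes\cK_\chi(x-b_1)\otimes\dots\otimes\cK_\chi(x-b_s)\big)
\]
is killed by a symmetric power if the number of Fourier transforms is even, and by an exterior power if it is odd.
\item The stalks of $\cE$ at $k$-points and the motive $R\Gamma_c(\A^1,\cE)$ are Schur-finite.
\end{enumerate}
\end{theorem}

For instance, let $p>0$ and let $q$ be a power of $p$. Let $x_i\colon C_i\to\A^1$, $1\leq i\leq m$, be finite abelian \'etale covers of open subsets of $\A^1$. Then the cover of $C_1\times\dots\times C_m$ defined by $z^q-z=x_1x_2+\dots+x_{m-1}x_m$ has a Schur-finite motive (Corollary \ref{cor:covers}).

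We do not know how to replace Schur-finiteness by finite-dimensionality for all the pure motives arising from Theorem \ref{thm:A}(2). We can do so in the following two situations.

\begin{theorem}[cf.\ Section \ref{sec:poly}]\label{thm:B}
Let $V_1,\dots,V_m\in xk[x]$ have degrees which are at least $3$ and invertible in $k$. Set $N=\prod_i(\deg V_i-1)$ and
\[
H=R\Gamma_c\Big(\A^m,\E\Big(\sum_{i=1}^mV_i(x_i)+\sum_{i=1}^{m-1}x_ix_{i+1}\Big)\Big).
\]
Then $\Sym^{N+1}H=0$ if $m$ is odd, and $\bigwedge^{N+1}H=0$ if $m$ is even.
\end{theorem}

\begin{theorem}[cf.\ Section \ref{sec:surfaces}]\label{thm:C}
Let $p>0$ and let $q$ be a power of $p$. Let $f,g$ be rational functions on $\mathbb{P}^1$ whose poles have orders prime to $p$, and which do not both have a double pole at $\infty$. Then every smooth projective surface birational to
\[
z^q-z=f(x)+xy+g(y)
\]
has a finite-dimensional Chow motive.
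\end{theorem}

These motives are not all of abelian type (Remark \ref{rem:nonabelian}). Over a finite field, Theorem \ref{thm:C} implies that the higher $K$-groups of these surfaces are torsion, as predicted by Parshin (Corollary \ref{cor:parshin}).

Let us describe the proof of Theorem \ref{thm:A}. For $\ell$-adic sheaves, Deligne deduced the vanishing of the cohomology of high symmetric powers of a curve from the finite-dimensionality of the cohomology of the curve, cf.\ the appendix to \cite{Dri}. We need to argue in the opposite direction, and so we need a geometric reason for the vanishing. We first express the $d$-th symmetric or exterior power of $R\Gamma_c(\A^1,\cE)$ as the cohomology of a sheaf $\W$ on $\mathfrak{gl}_d$. This step adapts familiar ideas: the compatibility of the Fourier transform with Springer's construction \cite{Spr,Bry}, and the reduction of a chain of coupled matrices to their eigenvalues \cite{Meh}.

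We then stratify $\mathfrak{gl}_d$. Some strata contribute nothing for a linear reason. The others contribute constant terms of $\W$, and these vanish because our operations commute with constant terms. Cuspidality is used in a similar way, to discard the degenerate strata in a space of homomorphisms of vector bundles, by Gaitsgory \cite[Appendix A]{Gai} and by Ansch\"utz--Le Bras \cite[Section 5.4]{AL}. The new ingredients here are a bound, independent of $d$, for the rank of the non-zero Fourier coefficients of $\W$ (Proposition \ref{prop:stable}) and a stratification adapted to this bound (Theorem \ref{thm:vanishing}).

\section{Notation}

The following notation is used in the whole paper.
\begin{itemize}
\item $k$ is an algebraically closed field of characteristic $p\geq0$.
\item Motives and Chow groups have coefficients in $\Qbar$.
\item The symbol $\doteq$ denotes an isomorphism up to a twist $(n)[2n]$, $n\in\mathbb{Z}$.
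\item $V=k^d$ has basis $v_1,\dots,v_d$, and $\fg=\End(V)$.
\item $\mathfrak{b}\subset\fg$ consists of the upper triangular matrices, and $\ft=\A^d$.
\item $e\in\fg$ is defined by $ev_i=v_{i+1}$ for $i<d$ and $ev_d=0$.
\item For a subspace $S\subseteq V$, we denote by $\mathfrak{p}_S\subseteq\fg$ its stabilizer, and set $\fu_S=\Hom(V/S,S)\subseteq\mathfrak{p}_S$.
\item A linear form on $\Hom(E,E')$ is identified with a map $B\colon E'\to E$ by the trace pairing. In particular, it has a rank.
\end{itemize}
Statements about individual matrices and subspaces refer to geometric points, with values in arbitrary algebraically closed extensions of $k$.

\section{Motivic sheaves and the Fourier transform: recollection}

\subsection{The categories of sheaves}

Let $\DM(X)$ be the category of motivic sheaves on $X$, cf.\ \cite{CD}. If $p>0$, we set $\D(X)=\DM(X)$, fix a non-trivial character $\psi$ of $\F_p$, and let $\E(h)$ be the $\psi$-part of the motive of the cover $z^p-z=h$, for $h\in\mathcal{O}(X)$.

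If $p=0$, we let $\D(X)$ be the category of exponential motives of Gallauer--Pepin Lehalleur \cite{GPL}, and $\E(h)$ their exponential twist. Thus $\D(X)$ is the kernel of $a_!\colon\DM(X\times\A^1)\to\DM(X)$, where $a$ is the projection, and its tensor product is convolution.

In both cases $\D$ is a six functor formalism of stable symmetric monoidal $\infty$-categories, $\E(h+h')\cong\E(h)\otimes\E(h')$, and $R\Gamma_c(\A^1,\E(x))=0$. All our objects are constructible. We write pullbacks as substitutions and $!$-pushforwards along projections as integrals, and we often omit the sign $\otimes$. Besides base change and the projection formula, we use the following properties.
\begin{enumerate}
\item An integral vanishes if it vanishes on each successive difference of a finite filtration by closed subschemes.
\item An object vanishes if its geometric stalks do. Hence an integral over $X$ vanishes if it vanishes on all geometric fibres of some morphism $X\to Y$.
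\item For a vector bundle $E$, one has $\int_{v\in E}\E(\xi(v))\doteq\delta_0(\xi)$. Consequently the Fourier transform $\widehat{\mathcal{F}}(\xi)=\int_v\mathcal{F}(v)\E(\xi(v))$ is an equivalence and satisfies the inversion, convolution and Plancherel formulas, cf.\ \cite{Lau} and, for motivic or exponential sheaves, \cite{CHS,Vir,Zho}. For a subspace $E'\subseteq E$ and a linear form $\xi'$ on $E'$, it also follows that
\begin{equation}\label{eq:restrict}
\int_{v\in E'}\mathcal{F}(v)\E(\xi'(v))\doteq\int_{\xi|_{E'}=\xi'}\widehat{\mathcal{F}}(\xi).
\end{equation}
\item If $X_1,X_2$ are smooth of pure dimension $n$ and $f_i\colon X_i\to X$ are proper, then
\begin{equation}\label{eq:hom}
\Hom_{\D(X)}(f_{1!}\one,f_{2!}\one)=\CH_n(X_1\times_XX_2),
\end{equation}
compatibly with restriction to open subsets of $X$.
\end{enumerate}

For $\DM$, property (4) is proved in \cite{Jin}. It persists for exponential motives for the following reason. Let $i$ be the zero section of $a$. The functor $\DM(X)\to\D(X)$ is $\Pi i_*$, where $\Pi=\mathrm{fib}(\mathrm{id}\to a^!a_!)$ is right adjoint to the inclusion of $\D(X)$. The Euler class of a trivial bundle is zero, so $i^*\Pi i_*M\cong M\oplus M(1)[1]$. Therefore
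\[
\Hom_{\D}(M,M')=\Hom_{\DM}(M,M')\oplus\Hom_{\DM}(M(1)[1],M').
\]
In the situation of (4), the last group is a higher Chow group of simplicial degree $-1$, hence zero.

\subsection{Rank one twists}

Let $Q\in k[X]$ be monic and let $n_\infty\geq0$. Consider the algebraic group
\[
J=(k[X]/Q)^\times\times\big(1+Tk[T]/T^{n_\infty+1}\big).
\]
For $A\in\fg$ such that $Q(A)$ is invertible, set $j(A)=(\det(X-A),\det(1-TA))\in J$.

\begin{definition}\label{def:rankone}
Let $\mathcal{C}\in\D(J)$ satisfy $\mathcal{C}(uu')\cong\mathcal{C}(u)\otimes\mathcal{C}(u')$ and $\mathcal{C}(1)\cong\one$. We denote by $L_d\in\D(\fg)$ the extension by zero of $j^*\mathcal{C}$. We call $L=L_1\in\D(\A^1)$ a \emph{rank one twist} of level $\deg Q+n_\infty$.
\end{definition}

The object $L_d(A)$ depends only on the characteristic polynomial of $A$. On block triangular matrices, it is the product of the corresponding objects for the diagonal blocks.

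\begin{example}
The group $J$ is a generalized Jacobian of $\mathbb{P}^1$. Every finite abelian \'etale cover of an open subset of $\A^1$ is pulled back from an isogeny onto some $J$, cf.\ \cite[Chapter VI]{Ser}. Its characters therefore define rank one twists. For $L=\cK_\chi(x-b)$ we have $L_d(A)\cong\cK_\chi(\det(A-b))$.

For a rational function $g$, the residue theorem for $g\,dP/P$, with $P=\det(X-A)$, shows that $\tr g(A)$ is, up to a constant, an additive function of $j(A)$ for a suitable $J$. So $\E(g)$ is a rank one twist after adding a constant to $g$. No constant is needed if $p>0$ or if $g\in xk[x]$, and then $L_d(A)\cong\E(\tr g(A))$.
\end{example}

\subsection{Finiteness conditions}

Schur-finite objects of $\D(k)$ are stable under sums, summands, shifts and tensor products. If two terms of an exact triangle are Schur-finite, then so is the third. This follows from the Littlewood--Richardson filtration on a Schur functor of an extension, cf.\ \cite{Del,Gul,Maz}.

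Finite-dimensionality is a birational invariant of smooth projective surfaces. A homologically trivial endomorphism of a finite-dimensional Chow motive is nilpotent \cite{Kim}. Algebraically trivial cycles are $\otimes$-nilpotent \cite{Voe,Voi}. Finally, the $\otimes$-nilpotent morphisms form a tensor ideal, and a $\otimes$-nilpotent endomorphism of a Chow motive is nilpotent \cite{Kim}.

\section{Symmetric powers as matrix integrals}

For every $d\geq1$, we consider the following operations on $\D(\fg)$.
\begin{enumerate}
\item The Fourier transform $\FT\W(A')=\int_A\W(A)\E(\tr AA')$.
\item The twists $\W\mapsto\W\otimes L_d$.
\item The substitutions $\W\mapsto\W(aA+b)$, for $a\in k^\times$ and $b\in k$.
\item The inversion $\W\mapsto\W(A^{-1})$, extended by zero to the non-invertible matrices.
\end{enumerate}
A \emph{word} is a finite sequence of these operations. It acts on $\D(\fg)$ for all $d$ at once.

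Let $\W_0\in\D(\fg)$ be the constant sheaf on $e+\mathfrak{b}$, extended by zero. For $d=1$ it is the constant sheaf on $\A^1$. The sheaves in Theorem \ref{thm:A} are thus the $\cE=w(\one)$, for $w$ a word.

If $A\in e+\mathfrak{b}$ has characteristic polynomial $P$, then $v_1$ is a cyclic vector and gives an isomorphism
\begin{equation}\label{eq:cyclic}
(V,A)\cong(k[X]/P,X).
\end{equation}
Under it, $v_i$ corresponds to a monic polynomial of degree $i-1$. Conversely, $P$ and these polynomials can be chosen freely, and they determine $A$.

\begin{proposition}\label{prop:springer}
Let $w$ be a word and set $H=R\Gamma_c(\A^1,w(\one))$. Then
\[
\int_\fg w(\W_0)\doteq
\begin{cases}
\Sym^dH&\text{if $w$ contains an even number of Fourier transforms,}\\
\bigwedge^dH&\text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{proof}
We may assume $d\geq2$. Let $\tilde\fg$ be the variety of pairs $(A,F)$, where $F$ is a complete $A$-stable flag. Let $\pi\colon\tilde\fg\to\fg$ be the projection, and let $\tau\colon\tilde\fg\to\ft$ record the eigenvalues on the graded pieces. Set
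\[
\cS=(\pi,\tau)_!\one\in\D(\fg\times\ft).
\]

\emph{Step 1: the Springer action.} The variety $\tilde\fg\times_\fg\tilde\fg$ is the union of $d!$ vector bundles over the orbits of pairs of flags. Each has dimension $d^2$ and meets the regular semisimple locus. Hence, by \eqref{eq:hom}, the groups $\End(\pi_!\one)$ and $\Hom(\cS,\sigma^*\cS)$, for $\sigma\in\Sd$, do not change on restriction to that locus.

Over the regular semisimple locus, $(\pi,\tau)$ is a closed immersion with $\Sd$-stable image. Thus $\End(\cS)=\Qbar$, and the evident $\Sd$-equivariant structure extends uniquely to $\cS$. Here and below equivariance is meant in the homotopy category.

The averaging idempotent on $\pi_!\one=\int_\ft\cS$ equals $1/d!$ times the composite of the trace and the unit $\pi_!\one\to\one\to\pi_!\one$, since this holds over the regular semisimple locus. So, if we set
\[
\Phi(\W)(t)=\int_A\W(A)\cS(A,t),
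\]
then $\Phi(\W)$ is an equivariant object on $\ft$, and
\begin{equation}\label{eq:invariants}
\Big(\int_\ft\Phi(\W)\Big)^{\Sd}\cong\int_\fg\W.
\end{equation}

\emph{Step 2: the initial sheaf.} By \eqref{eq:cyclic}, the stable flags of $A\in e+\mathfrak{b}$ correspond to the ordered factorizations of $P$. The preimage of $e+\mathfrak{b}$ in $\tilde\fg$ is therefore the product of $\ft$ with an affine space, and $\Phi(\W_0)\doteq\one$. The equivariant structure is given by a character of $\Sd$. This character is trivial by \eqref{eq:invariants}, as $\int\W_0\neq0$.

\emph{Step 3: twists and homographies.} The object $L_d$ is pulled back from the space of characteristic polynomials, and on the support of $\cS$ we have $\det(X-A)=\prod(X-t_i)$. Hence $\Phi(\W\otimes L_d)\cong\Phi(\W)\otimes L^{\boxtimes d}$. This is equivariant. Indeed, the isomorphism $\mathcal{C}(u_1\cdots u_d)\cong\mathcal{C}^{\boxtimes d}$ on $J^d$ is equivariant up to scalars, and restriction to the origin shows that the scalars are $1$.

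Affine substitutions and inversion lift to $\tilde\fg$, the latter over the invertible matrices, and they commute with $\Sd$. By the uniqueness in Step 1, $\Phi$ intertwines them equivariantly with the same operations in each coordinate of $\ft$.

\emph{Step 4: the Fourier transform.} We have
\[
\int_{A'}\cS(A',t)\E(\tr AA')\doteq\int_{t'}\cS(A,t')\E\Big(\sum_it_it_i'\Big).
\]
To see this, fix a flag $F$. The $A'$ which stabilize $F$ with eigenvalues $t$ form a coset of the nilradical of the stabilizer of $F$. Integrating over this coset forces $A$ to stabilize $F$, and then $\tr AA'=\sum t_it_i'$ with $t'=\tau(A,F)$.

Both sides are equivariant for the action of $\Sd$ on $t$. Their endomorphism ring is $\Qbar$, because the Fourier transform is an equivalence. The two equivariant structures thus differ by a character $\kappa$ of $\Sd$, and
\[
\Phi(\FT\W)\doteq\widehat{\Phi(\W)}\otimes\kappa
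\]
for all $\W$. Take $\W=\W_0$. Then $\int\FT\W_0\doteq\W_0(0)=0$, while $\int\widehat{\Phi(\W_0)}\doteq\one$ with trivial action. By \eqref{eq:invariants}, $\kappa$ is the sign character.

Altogether, $\Phi(w(\W_0))\doteq w(\one)^{\boxtimes d}\otimes\mathrm{sgn}^n$, where $n$ is the number of Fourier transforms in $w$. Now apply \eqref{eq:invariants} and the K\"unneth formula.
\end{proof}

\section{Constant terms and Fourier coefficients}

From now on we fix $U=\langle v_1,\dots,v_{\lfloor d/2\rfloor}\rangle\subset V$.

\subsection{Almost stable subspaces}\label{sec:linear}

Let $A$ be an endomorphism of a vector space and let $W$ be a subspace. For $t\geq0$ set
\[
W_{-t}=\{w: A^jw\in W\text{ for }0\leq j\leq t\},\qquad W_{+t}=\sum_{j=0}^tA^jW.
\]
Let $\rho_t(W)=\dim W_{-t}/W_{-t-1}$ and $\partial W=\rho_0(W)$. Thus $\partial W$ is the rank of the map from $W$ to the quotient by $W$ induced by $A$, and $\dim W_{+t}/W\leq t\,\partial W$.

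The endomorphism $A$ induces injections $W_{-t-1}/W_{-t-2}\to W_{-t}/W_{-t-1}$. So $\rho_t(W)$ is non-increasing in $t$, and
\begin{equation}\label{eq:window}
\rho_t(W)=\rho_{t+h}(W)\quad\Longrightarrow\quad W_{-t}=(W_{-t-h})_{+h}.
\end{equation}
None of the spaces $W_{\pm t}$ changes if we add to $A$ a map which kills $W$ and has image in $W$.

\subsection{Width and cuspidality}

Let $\fg_{r}\subseteq\fg$ be the closed subset where $\partial U\leq r$.

\begin{definition}
An object $\W\in\D(\fg)$ has \emph{width at most $r$} if its Fourier coefficients
\[
c_\W(A,B)=\int_{\varepsilon\in\fu_U}\W(A+\varepsilon)\E(\tr\varepsilon B),\qquad A\in\fg,\quad B\colon U\to V/U,
\]
vanish unless $A\in\fg_r$ and $\rk B\leq r$.
\end{definition}

By Fourier inversion, such a $\W$ is supported on $\fg_r$.

\begin{definition}
A subspace $S\subset V$ is \emph{non-transversal} if $S\cap U\neq0$ and $S+U\neq V$. An object $\W\in\D(\fg)$ is \emph{$U$-cuspidal} if the constant term
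\[
\int_{\varepsilon\in\fu_S}\W(A+\varepsilon)
\]
vanishes for every non-transversal $S$ and every $A\in\mathfrak{p}_S$.
\end{definition}

\begin{proposition}\label{prop:stable}
For every word $w$ there is an integer $r\geq1$ such that, for all $d$, the object $w(\W_0)$ is $U$-cuspidal and of width at most $r$. The integer $r$ depends only on the length of $w$ and on the levels of its twists.
\end{proposition}

\begin{proof}
\emph{Cuspidality.} Let $A\in e+\mathfrak{b}$. Under \eqref{eq:cyclic}, $U$ consists of the polynomials of degree less than $\dim U$, and a stable subspace $S$ is generated by a divisor $P'$ of $P$. If $\deg P'\geq\dim U$, then $S\cap U=0$. Otherwise $S+U=V$. So $\W_0$ vanishes on $\mathfrak{p}_S$ for every non-transversal $S$.

Let now $A\in\mathfrak{p}_S$. Twists are constant on $A+\fu_S$. Affine substitutions permute the cosets of this form, and inversion permutes those consisting of invertible matrices. Finally,
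\[
\int_{\varepsilon\in\fu_S}\FT\W(A+\varepsilon)\doteq\int_{A'\in\mathfrak{p}_S}\W(A')\E(\tr AA'),
\]
and $\tr AA'$ is constant on the cosets of $\fu_S$. Hence all four operations preserve $U$-cuspidality.

\emph{Width.} The sheaf $\W_0$ is supported on $\fg_1$ and invariant under translation by $\fu_U$, so its width is at most $1$. Assume that $\W$ has width at most $r$. Affine substitutions clearly preserve this bound. We treat the other three operations.

\emph{The Fourier transform.} Write $A$ in blocks $A_{12}\in\fu_U$, $A_{21}\colon U\to V/U$ and $A_0=(A_{11},A_{22})$. Let $\W^\sharp(B,A_0,A_{21})$ be the partial Fourier transform of $\W$ in the variable $A_{12}$. Our assumption says that $\W^\sharp$ is supported where $B$ and $A_{21}$ have rank at most $r$. Fourier inversion gives
\[
(\FT\W)^\sharp(B',A_0',A_{21}')\doteq\int_{A_0}\W^\sharp(A_{21}',A_0,-B')\E(\tr A_0A_0').
\]
Thus $\FT\W$ has width at most $r$.

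\emph{Twists.} Let $L$ have level $n=\deg Q+n_\infty$, and fix $A\in\fg_r$. The space $U_{-n}$ and the restriction of $Q(A')$ to it are the same for all $A'\in A+\fu_U$. If this restriction is not injective, then $L_d$ vanishes on $A+\fu_U$. Otherwise
\[
Y=Q(A)U_{-n}\subseteq U_{-n_\infty}
\]
has codimension at most $rn$ in $U$.

We claim that $L_d$ is invariant on $A+\fu_U$ under translation by any $\eta\in\Hom(V/U,Y)$. Write $\eta=Q(A')\eta'$ with $\eta'\colon V/U\to U_{-n}$, and $Q(X)-Q(A')=(X-A')G$ with $G$ a polynomial in $X$ and $A'$. Then
\begin{align*}
X-A'-\eta&\equiv(X-A')(1+G\eta')\pmod{Q(X)},\\
1-T(A'+\eta)&=(1-TA')\big(1-T(1-TA')^{-1}\eta\big).
\end{align*}
The maps $G\eta'$ and $T(1-TA')^{-1}\eta$ kill $U$ and take values in $U$, the second one modulo $T^{n_\infty+1}$. So the last factor in each line has determinant $1$, which proves the claim.

It follows that the Fourier transform of $L_d$ on $A+\fu_U$ is supported on the $B$ which kill $Y$. These have rank at most $rn$. By the convolution formula, $\W\otimes L_d$ has width at most $r(n+1)$.

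\emph{Inversion.} Let $\W'(A)=\W(A^{-1})$. The number $\partial U$ is the same for $A$ and $A^{-1}$, so $\W'$ is supported on $\fg_r$. We show that $c_{\W'}(A,B)=0$ if $A\in\fg_r$ and $\rk B>3r$. We may assume that $A$ is invertible.

The spaces $AU$, $U_{-1}$ and $K=A^{-1}U$ depend only on the coset $A+\fu_U$. Set
\[
\fn=\Hom(V/(U+K),AU_{-1}),\qquad\fn'=\Hom(V/(U+AU),U_{-1}).
\]
Both are subspaces of $\fu_U$, and the restriction of $B$ to $\fn$ has rank at least $\rk B-2r>r$. Let $A'\in A+\fu_U$ be invertible, with inverse $C$. For $\eta\in\fn$ we have $\eta C\eta=0$, and hence
\[
(A'+\eta)^{-1}=C-C\eta C.
\]
The map $\eta\mapsto-C\eta C$ is an isomorphism $\fn\cong\fn'$ which preserves the ranks of linear forms. The contribution of $A'+\fn$ to $c_{\W'}(A,B)$ is therefore, up to an invertible factor, the integral of $\W$ over $C+\fn'$ against a form of rank greater than $r$. Every extension of this form to $\fu_U$ has rank greater than $r$, so the contribution vanishes by \eqref{eq:restrict}. The cosets of $\fn$ without invertible elements contribute nothing. Thus $\W'$ has width at most $3r$.
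\end{proof}

\section{The vanishing theorem}

Fix distinct points $b_1,\dots,b_s\in k$ and a non-trivial Kummer character $\chi$. For an endomorphism $A$ of any vector space, set
\[
\cK(A)=\bigotimes_{i=1}^s\cK_\chi(\det(A-b_i)).
\]

\subsection{The Fourier coefficients of $\cK$}

The next lemma gives a condition under which $\cK$ has no Fourier coefficients of small rank.

\begin{lemma}\label{lem:highrank}
Let $A\in\End(V)$, let $W\subseteq V$ be a subspace, and let $0\leq h<s$. Assume that
\[
W=(W_{-h})_{+h}\qquad\text{and}\qquad W_{+s}\neq W_{+(s-1)}.
\]
Then for every $B\colon W\to V/W$ of rank at most $h$,
\[
\int_{\varepsilon\in\fu_W}\cK(A+\varepsilon)\E(\tr\varepsilon B)=0.
\]
\end{lemma}

\begin{proof}
Let $E_i$ be the space of linear forms on $W$ which kill $(A-b_i)W_{-1}$. For $\mu\in E_i$, $w\in W_{-h}$ and $j\leq h$, we have $\mu(A^jw)=b_i^j\mu(w)$. By the first assumption, a non-zero $\mu\in E_i$ is therefore non-zero on $W_{-h}$. By the Vandermonde determinant, non-zero elements taken from $h+1$ different $E_i$ are linearly independent. The forms which kill $\ker B$ span a space of dimension at most $h$. We can thus fix $i$ such that no non-zero element of $E_i$ kills $\ker B$.

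Set $K_j=\{v:(A-b_j)v\in W\}$. This space depends only on the coset $A+\fu_W$. Call $A'\in A+\fu_W$ \emph{good} if all $A'-b_j$ are invertible. We may assume that a good $A'$ exists, since otherwise the integrand is zero. Then $K_j=(A'-b_j)^{-1}W$, and partial fractions show that
\[
\dim\Big(W+\sum_jK_j\Big)=\dim W_{+s},\qquad\dim\Big(W+\sum_{j\neq i}K_j\Big)=\dim W_{+(s-1)}.
\]
By the second assumption, there is a linear form $\lambda$ on $V$ which kills $W$ and the $K_j$ with $j\neq i$, but not $K_i$.

We integrate first over the cosets of the subspace
\[
\{u\otimes\lambda:u\in\ker B\}\subseteq\fu_W,
\]
on which $\tr\varepsilon B$ vanishes. A coset without good points contributes nothing. If $A'$ is good, then
\[
\det(A'+u\otimes\lambda-b_j)=\det(A'-b_j)\big(1+\lambda((A'-b_j)^{-1}u)\big).
\]
For $j\neq i$ the last factor is $1$. For $j=i$ it is $1+\mu(u)$, where $\mu=\lambda\circ(A'-b_i)^{-1}|_W$ is a non-zero element of $E_i$. By the choice of $i$, the form $\mu$ is non-zero on $\ker B$. So the integral over the coset has $R\Gamma_c(\A^1,\cK_\chi)=0$ as a tensor factor.
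\end{proof}

\subsection{The stratification}

\begin{theorem}\label{thm:vanishing}
Let $r\geq1$, $n=r(r+1)$ and $s\geq(r+1)^{n+1}$. Assume that $U$ and $V/U$ have dimension greater than $ns$. If $\W\in\D(\fg)$ is $U$-cuspidal and of width at most $r$, then
\[
\int_{A\in\fg}\W(A)\cK(A)=0.
\]
\end{theorem}

\begin{proof}
It suffices to integrate over $\fg_r$. Set $t_i=(r+1)^i-1$ for $0\leq i\leq n+1$, so that
\begin{equation}\label{eq:scales}
t_{i+1}-t_i=r(t_i+1)<s\qquad(0\leq i\leq n).
\end{equation}

\emph{Step 1: a procedure.} To $A\in\fg_r$ we attach $A$-stable subspaces $0=S_0\subseteq S_1\subseteq\cdots$ and integers $n=i_{-1}\geq i_0\geq i_1\geq\cdots$. Write $U^\nu$ for the image of $U$ in $V/S_\nu$. Note that $\partial U^\nu\leq r$.

At stage $\nu\geq0$, let $i_\nu$ be the largest $i\leq i_{\nu-1}$ such that $\rho_{t_i}(U^\nu)=\rho_{t_{i+1}}(U^\nu)$. Set $t=t_{i_\nu}$ and $W^\nu=(U^\nu)_{-t}$.
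\begin{itemize}
\item If $(W^\nu)_{+s}\neq(W^\nu)_{+(s-1)}$, we stop and say that $A$ has \emph{type I}.
\item Otherwise $(W^\nu)_{+s}$ is stable, and we let $S_{\nu+1}$ be its preimage in $V$. If $(U^{\nu+1})_{-t}=0$, we stop and say that $A$ has \emph{type II}. If not, we go on to stage $\nu+1$.
\end{itemize}

We check that the procedure is well defined and stops at a stage $\nu\leq r$. Suppose that it goes on after stage $\nu$, and set $\bar S=S_{\nu+1}/S_\nu$. If $\bar S$ were contained in $U^\nu$, we would have $\bar S=W^\nu$ and $(U^{\nu+1})_{-t}=0$. So $U^\nu\cap\bar S$ is a proper subspace of $\bar S$. It generates $\bar S$ under $A$, hence it is not stable. The rank of a block triangular map is at least the sum of the ranks of its diagonal blocks, so
\[
\partial U^\nu\geq\partial(U^\nu\cap\bar S)+\partial U^{\nu+1}>\partial U^{\nu+1}.
\]
This gives $\nu\leq r$. Moreover, $\rho_t(U^\nu)$ is non-increasing in $t$ with values in $[0,r]$. Hence $i_\nu$ exists and $i_\nu\geq i_{\nu-1}-r\geq n-r(\nu+1)\geq0$.

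Now stratify $\fg_r$ successively by the dimensions of the subspaces that the procedure inspects, including the $U+S_\nu$. In the search for $i_\nu$, the indices are inspected in decreasing order. Each subspace is the kernel or image of a map of vector bundles on a stratum of the previous stratification. We thus get a finite filtration by closed subsets, such that on each reduced stratum the procedure follows the same course and all inspected subspaces are subbundles. It suffices to show that the integral over each stratum $Z$ vanishes.

\emph{Step 2: strata of type I.} Let $A\in Z$ stop at stage $\nu$. Set $S=S_\nu$ and $\bar V=V/S$. Let $W\subseteq U$ be the preimage of $W^\nu$, and set
\[
\fn=\Hom(V/(U+S),W)\subseteq\fu_U.
\]
For $\varepsilon\in\fn$, the matrices $A$ and $A+\varepsilon$ agree on $U+S$. This restriction determines the procedure up to and including the construction of $W^\nu$. The spaces $(W^\nu)_{+j}$ are unchanged too, since $\varepsilon$ takes values in $W$. So $A+\fn\subseteq Z$, and these cosets are the non-empty fibres of the morphism $A\mapsto(S,W,A\bmod\fn)$. We show that the integral over $A+\fn$ vanishes.

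By \eqref{eq:restrict}, the Fourier transform of $\W$ on $A+\fn$ is supported on forms of rank at most $r$. By the Plancherel formula, it is enough to prove that the Fourier transform of $\cK$ on $A+\fn$ vanishes at each such form $B\colon W\to V/(U+S)$. We have
\[
\cK(A+\varepsilon)\cong\cK(A|_S)\otimes\cK(\bar A+\bar\varepsilon),
\]
where the bars denote the induced endomorphisms of $\bar V$. So the claim is clear unless $B$ kills $U\cap S$. In that case $B$ is a form on the subspace
\[
\Hom(\bar V/U^\nu,W^\nu)\subseteq\Hom(\bar V/W^\nu,W^\nu).
\]
As $\dim U^\nu/W^\nu\leq rt$, each extension of $B$ to the larger space has rank at most $h=r(t+1)$. By \eqref{eq:scales}, we have $h<s$ and $t+h=t_{i_\nu+1}$. The choice of $i_\nu$ and \eqref{eq:window} give $W^\nu=((W^\nu)_{-h})_{+h}$. Since $A$ has type I, Lemma \ref{lem:highrank} applies to $W^\nu\subseteq\bar V$ and to every extension of $B$. We conclude by \eqref{eq:restrict}.

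\emph{Step 3: strata of type II.} Let $A\in Z$ stop at stage $\nu$, and set $S=S_{\nu+1}$ and $t=t_{i_\nu}$. Each stage increases $\dim(U+S_\mu)$ by at most $rs$, so $\dim(U+S)/U\leq ns$. Since $(U^{\nu+1})_{-t}=0$, we also have $\dim U/(U\cap S)\leq rt\leq ns$. Therefore $S$ is non-transversal.

We claim that each $A'\in(A+\fu_S)\cap\fg_r$ lies in $Z$ and yields the same $S$. The matrices $A$ and $A'$ agree on $S$ and on $V/S$. Let $\mu\leq\nu+1$ and $t'\geq t$. For either matrix, the image of $(U^\mu)_{-t'}$ in $V/S$ is contained in $(U^{\nu+1})_{-t}=0$. Hence
\[
(U^\mu)_{-t'}=\big(U^\mu\cap(S/S_\mu)\big)_{-t'}.
\]
This space, and all the spaces $((U^\mu)_{-t'})_{+j}$, thus depend only on the restriction of the matrix to $S$. The indices $i_\mu$ are non-increasing and are searched for from above, so the procedure inspects $(U^\mu)_{-t'}$ only for $t'\geq t$. By induction on the stage, it runs identically for $A$ and $A'$. This proves the claim.

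Consequently, the non-empty fibres of the morphism $A\mapsto(S,A\bmod\fu_S)$ on $Z$ are the sets $(A+\fu_S)\cap\fg_r$. The sheaf $\cK$ is constant on $A+\fu_S$, and $\W$ vanishes outside $\fg_r$. The integral over such a fibre is therefore
\[
\cK(A)\otimes\int_{\varepsilon\in\fu_S}\W(A+\varepsilon),
\]
which is zero because $\W$ is $U$-cuspidal.
\end{proof}

\section{Application to iterated Fourier transforms}

\subsection{Schur-finiteness}\label{sec:schur}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\cE=w(\one)$. Let $r$ be as in Proposition \ref{prop:stable}, and set $s_0=(r+1)^{r(r+1)+1}$. For $s\geq s_0$ and $d$ large, Theorem \ref{thm:vanishing} gives $\int w(\W_0)\otimes\cK=0$. Proposition \ref{prop:springer}, applied to $w$ followed by the twist $\cK$, now gives (1).

For (2), let $x_0\in k$. Let $\cE'$ be the extension by zero of the restriction of $\cE$ to $\A^1\setminus\{x_0\}$. It is a rank one twist of $\cE$, with $Q=X-x_0$ and $\mathcal{C}=\one$. Choose points $b_i\neq x_0$, so many that (1) applies to both $\cE$ and $\cE'$. In the exact triangle
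\[
R\Gamma_c(\A^1,\cE'\otimes\cK)\to R\Gamma_c(\A^1,\cE\otimes\cK)\to\cE_{x_0},
\]
the first two terms are Schur-finite. Hence so is the third. Finally, $R\Gamma_c(\A^1,\cE)$ is the stalk of $\FT\cE$ at $0$.
\end{proof}

\begin{corollary}\label{cor:covers}
Let $q$ be a power of $p>0$, and let $x_i\colon C_i\to\A^1$ be finite abelian \'etale covers of open subsets of $\A^1$. Then the cover $Y$ of $C_1\times\dots\times C_m$ given by $z^q-z=\sum_{i<m}x_ix_{i+1}$ has a Schur-finite motive.
\end{corollary}

\begin{proof}
Decompose $R\Gamma_c(Y)$ under the Galois group of $Y$ over its image in $\A^m$. The summands are
\[
\int_{\A^m}L^{(1)}(x_1)\cdots L^{(m)}(x_m)\,\E\Big(a\sum_{i<m}x_ix_{i+1}\Big),
\]
where $a\in\F_q$ and the $L^{(i)}$ are rank one twists. If $a\neq0$, integrate over $x_1,\dots,x_{m-1}$ in this order and apply Theorem \ref{thm:A}(2). If $a=0$, the summand is a tensor product of motives covered by the same theorem.
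\end{proof}

\subsection{Polynomial potentials}\label{sec:poly}

For polynomial twists the matrix integral can be evaluated directly, and no auxiliary Kummer sheaves are needed.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $d=N+1$. By Proposition \ref{prop:springer}, we must show that $\E(\varphi)$ has integral zero over $Z_1=(e+\mathfrak{b})\times\fg^{m-1}$, where
\[
\varphi=\sum_{i=1}^m\tr V_i(A_i)+\sum_{i=1}^{m-1}\tr A_iA_{i+1}.
\]
Grade $\fg$ so that a matrix of degree $j$ sends each $v_l$ into $kv_{l+j}$. Then $e$ has degree $1$, $\mathfrak{b}=\fg^{\leq0}$, and the trace vanishes in non-zero degrees.

Let $\beta_ix^{n_i}$ be the leading term of $V_i'$, so that $n_i=\deg V_i-1\geq2$. Define
\[
a_1=1,\quad c_1=1,\qquad a_{i+1}=n_ia_i,\quad c_{i+1}=-\beta_ic_i^{n_i}.
\]
Set $A_{m+1}=0$. For $i\leq m+1$, let $Z_i\subseteq Z_1$ be the closed subset where
\[
A_l\in c_le^{a_l}+\fg^{<a_l}\qquad\text{for all }l\leq i.
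\]
Since $a_{m+1}=N<d$, we have $c_{m+1}e^{a_{m+1}}\neq0$, and $Z_{m+1}$ is empty.

Let $i\leq m$. The set $Z_i\setminus Z_{i+1}$ is stable under translating $A_i$ by $\varepsilon\in\fg^{\leq-a_{i+1}}$. For degree reasons, this translation changes $\varphi$ by
\[
\tr\big(\varepsilon\,(A_{i+1}-c_{i+1}e^{a_{i+1}})\big).
\]
Indeed, the term $A_{i-1}\varepsilon$ has negative degree. So does every monomial of $V_i(A_i+\varepsilon)$ which involves $\varepsilon$, except those with one factor $\varepsilon$ and $n_i$ factors $A_i$.

The annihilator of $\fg^{\leq-a_{i+1}}$ is $\fg^{<a_{i+1}}$, so the displayed linear form in $\varepsilon$ is non-zero outside $Z_{i+1}$. Hence the integral over each $Z_i\setminus Z_{i+1}$ vanishes.
\end{proof}

\section{Application to Artin--Schreier surfaces}\label{sec:surfaces}

We keep the assumptions of Theorem \ref{thm:C}. Let $O_1,O_2\subseteq\A^1$ be the complements of the poles of $f$ and $g$. Let $Y\to O_1\times O_2$ be the \'etale cover $z^q-z=f(x)+xy+g(y)$, with group $G=\F_q$.

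Let $\Sigma$ be the minimal resolution of the normalization of $\mathbb{P}^1\times\mathbb{P}^1$ in $Y$. It contains $Y$ and carries an action of $G$. Let $C$ be the normalization of the curve $\Sigma\setminus Y$. We fix a non-trivial character $\theta$ of $G$, with idempotent $e_\theta$, and a prime $\ell\neq p$.

\subsection{A relation in the Chow group}

An element of the group algebra of $G^d\rtimes\Sd$ defines a linear combination of graphs in $Y^d\times Y^d$.

\begin{lemma}\label{lem:relation}
For some $d$, the cycle attached to $\sum_{\sigma\in\Sd}\mathrm{sgn}(\sigma)\,\sigma\, e_\theta^{\otimes d}$ vanishes in $\CH^{2d}(Y^d\times Y^d)$.
\end{lemma}

\begin{proof}
Let $s$ be large and prime to $p$. Consider the smooth family
\[
\mathcal{Y}=\{(x,y,z,u,\tau)\in Y\times\mathbb{G}_m\times\A^1:u^\ell=1-\tau y^s\}
\]
over the $\tau$-line, with its action of $G\times\mu_\ell$. Let $Y'$ be its geometric generic fibre, and let $\chi$ be a non-trivial character of $\mu_\ell$.

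The polynomial $1-\tau y^s$ has $s$ distinct roots. So the summand of $R\Gamma_c(Y')$ cut out by $e_\theta e_\chi$ is of the form considered in Theorem \ref{thm:A}(1), for a word with one Fourier transform. Hence, for some $d$, the element
\[
\alpha=\sum_\sigma\mathrm{sgn}(\sigma)\,\sigma\,(e_\theta e_\chi)^{\otimes d}
\]
acts as zero on $R\Gamma_c(Y'^d)$. By Poincar\'e duality,
\[
\Hom\big(R\Gamma_c(Y'^d),R\Gamma(Y'^d)\big)=\CH^{2d}(Y'^d\times Y'^d).
\]
Here an automorphism followed by the canonical map corresponds to its graph. So the cycle attached to $\alpha$ vanishes on $Y'^d\times Y'^d$.

This relation descends to $k(\tau)$, and we specialize it to $\tau=0$, cf.\ \cite[Section 20.3]{Ful}. Graphs specialize to graphs, and the special fibre of $\mathcal{Y}$ is $Y\times\mu_\ell$. Restricting to the component where all $2d$ coordinates $u$ equal $1$ gives the lemma.
\end{proof}

\subsection{The boundary}

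\begin{lemma}\label{lem:boundary}
The $\theta$-part of $H^1(C,\overline{\mathbb{Q}}_\ell)$ is zero.
\end{lemma}

\begin{proof}
All sheaves in this proof are $\ell$-adic. We first show that $H_c^*(Y)_\theta\to H^*(Y)_\theta$ is an isomorphism. After rescaling, $\theta$ corresponds to the sheaf $\mathcal{L}_\psi(f+xy+g)$.

The sheaf $\mathcal{L}_\psi(f)$ is wildly ramified at each pole of $f$, so its $!$- and $*$-extensions to $\A^1$ agree. The $!$- and $*$-Fourier transforms of this extension also agree \cite[1.3.1.1]{Lau}. Call the result $\mathcal{F}$. It suffices to check that $\mathcal{F}\otimes\mathcal{L}_\psi(g)$ has only positive slopes at each point of $\mathbb{P}^1\setminus O_2$.

Let $n_f$ and $n_g$ be the orders of the poles of $f$ and $g$ at $\infty$. The stationary phase formula, cf.\ \cite[2.3, 2.4]{Lau} and \cite[7.4]{Kat90}, says the following. The complex $\mathcal{F}$ is tame at all finite points. At $\infty$, it is the sum of
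\begin{itemize}
\item one term for each finite pole $a$ of $f$, say of order $n$, which is the tensor product of $\mathcal{L}_\psi(ay)$ with a representation of pure slope $n/(n+1)$;
\item one term of pure slope $n_f/(n_f-1)$, if $n_f\geq2$.
\end{itemize}
Tameness settles the finite poles of $g$. At $\infty$, the terms of the first kind keep positive slopes after twisting, because $\mathcal{L}_\psi(ay+g)$ has integral slope. So does the last term, because $n_f/(n_f-1)\neq n_g$ unless $n_f=n_g=2$.

As $Y$ is affine, we get $H^1(\Sigma)_\theta\subseteq H^1(Y)_\theta\cong H^1_c(Y)_\theta=0$. Moreover, $H^2_c(Y)_\theta\to H^2(\Sigma)_\theta$ is injective. The exact sequence for $Y\subset\Sigma$ then gives $H^1(\Sigma\setminus Y)_\theta=0$. This group surjects onto $H^1(C)_\theta$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By birational invariance, it suffices to treat $\Sigma$. The invariant part of $h(\Sigma)$ is the motive of the rational surface $\Sigma/G$, so it is a sum of Tate motives.

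Consider $h(\Sigma)_\theta$. A numerically non-trivial cycle on a Chow motive splits off a Tate summand. We can therefore write $h(\Sigma)_\theta=T\oplus M$, where $T$ is a sum of Tate motives and all morphisms between $M$ and Tate motives are numerically trivial. On a surface, numerical and algebraic equivalence agree. So all these morphisms are $\otimes$-nilpotent.

By Lemma \ref{lem:boundary}, $h(C)_\theta$ is a sum of Tate motives. Hence the restriction and Gysin morphisms
\[
i^*\colon M\to h(C)_\theta,\qquad i_*\colon h(C)_\theta(-1)\to M
\]
are $\otimes$-nilpotent.

By Lemma \ref{lem:relation} and the localization sequence, the antisymmetrizer of $h(\Sigma)_\theta^{\otimes d}$ is a sum of cycles on $\Sigma^d\times\Sigma^d$, each pushed forward from a product in which one of the $2d$ factors $\Sigma$ is replaced by $C$. Compose on both sides with the projector onto $M^{\otimes d}$. Each term then factors through $i^*$ or $i_*$, tensored with identities. So the identity of $\bigwedge^dM$ lies in the tensor ideal generated by $i^*$ and $i_*$. It is therefore $\otimes$-nilpotent, and $\bigwedge^dM=0$.
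\end{proof}

The following consequence is obtained by the standard weight argument, cf.\ \cite{Kah}.

\begin{corollary}\label{cor:parshin}
Let $\Sigma_0$ be a smooth projective surface over a finite field $k_0$ which is geometrically birational to a surface as in Theorem \ref{thm:C}. Then $K_n(\Sigma_0)$ is torsion for all $n>0$.
\end{corollary}

\begin{proof}
The motive of $\Sigma_0$ is finite-dimensional, as this can be checked over $\overline{k}_0$. Let $h^0,\dots,h^4$ be its Chow--K\"unneth components. By Kimura's nilpotence theorem, the Frobenius of $h^i$ is annihilated by a power of its characteristic polynomial on $H^i$. The roots of that polynomial have absolute value $|k_0|^{i/2}$.

Frobenius acts on motivic cohomology of weight $j$ as $|k_0|^j$. Hence only $h^{2j}$ contributes in weight $j$. The higher Chow groups of $\Sigma_0$ in weights $0$ and $1$ are torsion in positive simplicial degree. The same holds in weight $2$, because $h^4$ is a Tate motive. Higher weights do not contribute.
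\end{proof}

\begin{remark}\label{rem:nonabelian}
Let $p$ be odd and let $k$ be an algebraic closure of $\F_p(t)$. Take $f=1/x$ and $g=t/y$. Then $H^2(\Sigma)$ contains the generic fibre of the Kloosterman sheaf of rank $3$. Its geometric monodromy group is $\mathrm{SL}_3$, and its local monodromy at $t=0$ is the exponential of a regular nilpotent element $\mathsf{n}$, cf.\ \cite[7.4.3, 11.1]{Kat88}. Thus $(\mathrm{ad}\,\mathsf{n})^4\neq0$ on $\mathfrak{sl}_3$.

On the $H^1$ of an abelian variety, a monodromy logarithm has square zero. So the cube of its adjoint action vanishes on the monodromy Lie algebra, and on all quotients of that Lie algebra. It follows that $h(\Sigma)$ is not of abelian type.
\end{remark}

\begin{remark}
If $f$ and $g$ both have a double pole at $\infty$, Lemma \ref{lem:relation} still holds, and the motive of $\Sigma$ is Schur-finite by Theorem \ref{thm:A}. However, the proof of Lemma \ref{lem:boundary} does not apply, and we do not claim finite-dimensionality in this case.
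\end{remark}

\end{document}
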